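\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,booktabs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\saw}[1]{(\!(#1)\!)}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
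\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\title[Exceptional del Pezzo surfaces]
{The Minimal Volume and the Maximal $\alpha$-Invariant of Exceptional del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an exceptional klt del Pezzo surface has anticanonical volume at least $\frac1{31801}$, and that exactly one surface attains this value. This settles a conjecture of Totaro in dimension two. We also prove that every klt del Pezzo surface has $\alpha$-invariant at most $\frac{21}2$ and has an $n$-complement with $n\le14$. Both bounds are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\bC$. A \emph{del Pezzo surface} is a projective klt surface $X$ with $-K_X$ ample. Its $\alpha$-invariant is
\[
\alpha(X):=\inf\{\lct(X,B)\mid 0\le B\sim_\bQ-K_X\},
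\]
and $X$ is \emph{exceptional} if $(X,B)$ is klt for every such $B$. If $D\in|-nK_X|$ and $(X,\frac1nD)$ is lc, then $\frac1nD$ is an \emph{$n$-complement} of $X$.

A non-exceptional del Pezzo surface has an $n$-complement with $n\in\{1,2,3,4,6\}$ \cite[Inductive Theorem 2.3]{Sho}. Exceptional del Pezzo surfaces form a bounded family \cite[Theorem 1.3]{Bir}, but they have not been classified. Many examples are weighted hypersurfaces \cite{JK,CPS,ELW}. Among them, Totaro \cite{Tot} singled out
\[
X_{354}=(x^2+y^3+z^7w+yzw^{17}=0)\subset\bP(177,118,49,11)
\]
and a hypersurface $X_{154}\subset\bP(77,45,19,14)$. Both are exceptional del Pezzo surfaces with $-K=\cO(1)$. The first has volume $\frac1{31801}$. The second has $\alpha$-invariant $\frac{21}2$, and $|-nK|=\emptyset$ for $0<n<14$.

\begin{conjecture}[{\cite[Conjecture 3.2]{Tot}, dimension two}]\label{conj}
No exceptional del Pezzo surface has smaller anticanonical volume than $X_{354}$.
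\end{conjecture}

\begin{question}[{\cite[Section 8]{Tot}; see also \cite{ELW}}]\label{ques}
Is $\frac{21}2$ the largest $\alpha$-invariant of a del Pezzo surface?
\end{question}

Totaro notes that Conjecture \ref{conj} holds in Picard number one, by the classification in \cite{KM,Lac}. For arbitrary Picard number, J.~Liu and Shokurov \cite{LS} showed that the smallest minimal log discrepancy of an exceptional del Pezzo surface is $\frac3{35}$. They also bounded the Cartier index, and hence the reciprocal of the volume, by $2\cdot11^{128\cdot11^5}$. Recently Loginov \cite[Theorem 1.1 and Corollary 1.3]{Log} proved that the least complement index and the $\alpha$-invariant of a log del Pezzo pair with standard coefficients are at most $66$. This is optimal for pairs, and to our knowledge it is also the best bound available for surfaces without boundary.

We prove Conjecture \ref{conj} and answer Question \ref{ques}.

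\begin{theorem}\label{thm:main}
Let $X$ be a del Pezzo surface.
\begin{enumerate}
\item If $X$ is exceptional, then $K_X^2\ge\frac1{31801}$. More precisely, either $X\simeq X_{354}$ or $K_X^2\ge\frac1{26400}$.
\item $\alpha(X)\le\frac{21}2$.
\item $X$ has an $n$-complement for some $n\in\{1,\dots,11,13,14\}$.
\end{enumerate}
\end{theorem}

The constants $\frac1{31801}$, $\frac{21}2$ and $14$ are optimal by the two examples above. We do not claim that $\frac1{26400}$ is optimal. The proof involves no computer search.

\medskip
\noindent\textit{Sketch of the proof.}
Section \ref{sec:prelim} contains a Riemann--Roch formula and the results we quote. In Section \ref{sec:lower}, adjunction gives a lower bound for the volume when $|-nK_X|\ne\emptyset$ for some $n\le10$. We then assume that these ten linear systems are empty. In Section \ref{sec:sing} we show that $X$ has a singularity of minimal log discrepancy at most $\frac13$.

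In Section \ref{sec:model} we maximize the coefficient $b$ of a divisor $E$ over $X$ among all pairs $(X,B)$ with $B\sim_\bQ-K_X$. The result is crepant birational to a log Calabi--Yau pair $(S,bE)$ of Picard number one. In Section \ref{sec:class} we prove that $K_S+bE$ has index $11$, $13$ or $14$. In the main case, $E$ is a smooth rational curve through three singular points, and Riemann--Roch forces three Beatty sequences attached to these points to be disjoint. In Sections \ref{sec:volume} and \ref{sec:alpha} we recover $X$ from $S$ by toric extractions and estimate its volume and $\alpha$-invariant.

Several of the methods have a history. Volume estimates by adjunction go back to Koll\'ar \cite{Kol}. The construction of $(S,bE)$ is a variant of the hunt of Keel and M\textsuperscript{c}Kernan \cite{KM} and of the reductions in \cite{Sho,LS}. Toroidal extractions over a rank-one model are used by J.~Liu and Shao \cite[Section 6]{LSh} to identify a stable pair of minimal volume with a weighted hypersurface.

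\section{Preliminaries}\label{sec:prelim}

We write $\ld(F;T,\Delta)$ for the log discrepancy of a divisor $F$ over a pair $(T,\Delta)$, and call $1-\ld(F;T,\Delta)$ its \emph{coefficient}. Birational transforms of a curve usually keep its name. We put $\saw x=\{x\}-\frac12$ for $x\notin\bZ$, and $\saw x=0$ for $x\in\bZ$. ``Vanishing'' means Kawamata--Viehweg vanishing or its Serre dual.

\subsection{Toric germs and adjunction}\label{ss:toric}

Over a klt pair whose boundary has simple normal crossings, every exceptional divisor of log discrepancy at most $1$ is obtained by blowing up crossings. Hence such divisors over a toric klt germ are toric; compare \cite[Section 2.3]{LSh}.

Let $E$ be a curve through a singular point of a surface $T$, and suppose that $(T,E)$ is plt there. The germ is analytically toric. We take its cone to be spanned by $(1,0)$ and $(\ell,r)$ with $1\le\ell<r$, where $(\ell,r)$ corresponds to $E$, and call $r$ the \emph{order} of the point. Let $C$ correspond to a primitive vector $(p,q)$ in the interior, and put $j:=pr-q\ell$. Then
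\begin{equation}\label{eq:toric}
\lambda_C(s):=\ld(C;T,(1-s)E)=\frac{j+qs}r .
\end{equation}
After $C$ is extracted, it meets $E$ at a point of order $j$, and $C\cdot E=1/j$.

The minimal resolution of the germ is a chain. Its \emph{near curve} meets $E$, and has $j=1$ and $q<r$ prime to $r$. The coefficient of the near curve for $(T,bE)$, $0<b<1$, is therefore at least $b(1-\frac1r)$. The \emph{far curve} corresponds to $(1,1)$. If $x$ is its coefficient and $a=1-b$, then
\begin{equation}\label{eq:far}
\lambda_C(a)=p-qx,\qquad rx+a=\ell .
\end{equation}
If $(T,E)$ is plt along $E$, every Weil divisor $\Gamma$ gives an exact sequence
\begin{equation}\label{eq:restrict}
0\to\cO_T(\Gamma-E)\to\cO_T(\Gamma)\to\cO_E(\fl{\Gamma|_E})\to0 .
\end{equation}

\begin{lemma}\label{lem:adj}
Let $(T,R)$ be a projective lc surface pair with $R$ reduced, and let $E$ be a component of $R$ with $(K_T+R)\cdot E>0$. Then this number is $\frac1{42}$ or at least $\frac1{24}$. In the first case $E\simeq\bP^1$, the pair is plt along $E$ with three singular points of orders $2,3,7$, and $E^2$ has denominator $42$.
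\end{lemma}

\begin{proof}
The different has standard coefficients, and the two smallest positive degrees of orbifold canonical divisors come from the signatures $(2,3,7)$ and $(2,3,8)$. Modulo $\bZ$, $E^2$ is the sum of the reduced fractions $q/r$ of the three near curves.
\end{proof}

\subsection{A Riemann--Roch formula}

We only need the odd part of the Riemann--Roch formula; see \cite{Bla} for the full formula.

\begin{lemma}\label{lem:RR}
Let $T$ be a projective klt surface with minimal resolution $\pi\colon\tilde T\to T$. Let $D$ be either
\begin{enumerate}
\item a Weil divisor, or
\item a numerically trivial $\bQ$-divisor whose fractional part has support a smooth rational curve $E$, with $(T,E)$ plt.
\end{enumerate}
Let $\sum E_i$ be the reduced exceptional divisor, together with $E$ in case {\rm(2)}. Let $v_i$ be the valency of $E_i$ in its dual graph, and $f_i$ the coefficient of $E_i$ in $\pi^*D$. Then
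\[
\chi(\fl{-D})-\chi(\fl D)=K_T\cdot D+\sum(2-v_i)\saw{f_i}.
\]
\end{lemma}

\begin{proof}
The local cyclic cover of $T$ defined by $D$ has quotient singularities, and so does the normalization $\Spec\bigoplus_i\cO(\fl{i\pi^*D})$ of $\tilde T$ in it. These singularities are rational, so $R^1\pi_*\cO(\fl{\pm\pi^*D})=0$, and we may compute on $\tilde T$.

Put $F=\{\pi^*D\}$ and $R=\Supp F$, so that $\{-\pi^*D\}=R-F$. Since $\pi^*D\cdot E_i=0$, Riemann--Roch gives
\[
\chi(\fl{-D})-\chi(\fl D)=K_T\cdot D+\tfrac12(R-2F)\cdot(K_{\tilde T}+R).
\]
This is the stated formula with valencies counted in $R$. It remains to see that $\sum\saw{f_i}=0$, summed over the neighbours of any $E_k$ with $f_k\in\bZ$. The sum of these $f_i$ is an integer, so the claim holds if at most two of them are non-integers. If $E_k$ is a fork, the denominators of the three $f_i$ divide the determinants of the branches, which are $(2,2,n)$ or $(2,3,n)$ with $n\le5$ in the second case. Three such non-integers never have integral sum.
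\end{proof}

\subsection{Quoted results}

\begin{theorem}[{\cite[Theorem 1.5]{HMX}}]\label{thm:acc}
The numbers $b$ for which there is a projective klt surface pair $(S,bE)$, with $E$ a prime divisor and $K_S+bE\equiv0$, satisfy the ascending chain condition.
\end{theorem}

\begin{theorem}[\cite{Bel}]\label{thm:bel}
A del Pezzo surface of Picard number one has at most four singular points.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.6]{BS}; see also \cite[Introduction]{Wah}}]\label{thm:BS}
Suppose that a normal surface singularity has a smoothing whose Milnor fibre is $\bQ$-acyclic. Suppose that its minimal resolution graph is a star of rational curves with four arms and central weight at most $-3$. Then the central weight is $-3$, and three of the arms have determinants $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{theorem}

\section{A lower bound}\label{sec:lower}

\begin{proposition}\label{prop:small}
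Let $X$ be an exceptional del Pezzo surface with $|-nK_X|\neq\emptyset$ for some $1\le n\le10$. Then $K_X^2\ge\frac1{24192}$ and $\alpha(X)\le10$.
\end{proposition}

\begin{proof}
Take $D\in|-nK_X|$. Clearly $\alpha(X)\le n$. Let $W$ be a log resolution of $(X,D)$, and let $R=\sum E_i$ consist of the exceptional curves and the components of $D$. The log discrepancies $a_i$ of the $E_i$ for the klt pair $(X,\frac1nD)$ are positive multiples of $\frac1n$. The divisor $K_W+R\equiv\sum a_iE_i$ is big, because $R$ supports the pullback of $D$. On the log canonical model $(T,R_T)$ of $(W,R)$ we get
\[
(n-1)^2K_X^2=\vol(K_X+D)\ge\vol(K_W+R)=\sum_{E_i\subset R_T}a_i\,(K_T+R_T)\cdot E_i .
\]
By Lemma \ref{lem:adj} the sum is at least $\frac1{42n}$, which suffices for $n\le9$.

Let $n=10$. The sum is at least $\frac1{240}$, which again suffices, unless $R_T$ is a single curve $E$ with $K_T+E\equiv\frac1{10}E$ and $(K_T+E)\cdot E=\frac1{42}$. But then $E^2=\frac5{21}$, contrary to Lemma \ref{lem:adj}.
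\end{proof}

We call a del Pezzo surface $X$ \emph{sparse} if it is exceptional and $|-nK_X|=\emptyset$ for $1\le n\le10$.

\section{Singularities of sparse surfaces}\label{sec:sing}

\begin{proposition}\label{prop:third}
If $X$ is sparse, then some divisor $F$ over $X$ has $\ld(F;X,0)\le\frac13$.
\end{proposition}

\begin{proof}
\emph{Step 1. Identities.}
Form a multiset $\mathcal B\subset(0,1)$ from the minimal resolutions of the points of $X$ that are not Du Val. It consists of the coefficients of the end curves and the log discrepancies of the forks. A chain with one curve has two equal ends. By vanishing, Serre duality and Lemma \ref{lem:RR},
\[
h^0(-mK_X)-h^0(-(m-1)K_X)=mK_X^2+\sum_{x\in\mathcal B}\saw{mx}\qquad(m\ge1).
\]
The left side is $-1$ for $m=1$ and $0$ for $2\le m\le10$. The case $m=1$ gives
\[
g:=\sum_{x\in\mathcal B}(\tfrac12-x)=1+K_X^2>1 .
\]
Moreover, the numbers $\saw{mx}-m\saw x=\frac12\sum_{0<k<m}\sgn(\frac km-x)$ add up to $m$ for $2\le m\le10$. Put
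\[
f_m:=\frac12\sum_{x\in\mathcal B}\ \sum_{0<k<m,\ (k,m)=1}\sgn\Bigl(\frac km-x\Bigr).
\]
M\"obius inversion yields
\begin{equation}\label{eq:f}
(f_2,f_3,f_4,f_6,f_7,f_9,f_{10})=(2,3,2,1,7,6,3).
\end{equation}
For $m\ge3$, an element $x<\frac12$ contributes to $f_m$ the number of reduced fractions $\frac km$ in $[x,\frac12)$, where $\frac km=x$ counts one half. The element $1-x$ contributes the negative of this.

\smallskip
\emph{Step 2. The possible singularities.}
Suppose that all log discrepancies exceed $\frac13$. Consider a chain $[e_1,\dots,e_n]$ with log discrepancies $a_i$ and end coefficients $x,x'$, and put $a_0=a_{n+1}=1$. Then
\[
a_{i-1}-2a_i+a_{i+1}=(e_i-2)a_i,\qquad\text{so}\qquad x+x'=\sum(e_i-2)a_i .
\]
Hence $\kappa:=\sum(e_i-2)\le3$. A $(-2)$-curve at an end has half the coefficient of its neighbour, so its coefficient is less than $\frac13$. There is thus at most one such end if $\kappa=2$, and none if $\kappa=3$. Solving the recursion gives the following table. Here $2^k$ denotes $k$ entries $2$, and $[e,2^{-1},e']$ means $[e+e'-2]$.
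\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{lll}
\toprule
\text{chain}&\min a_i&\text{condition for }\min a_i>\frac13\\
\midrule
{[2^{p-1},3,2^{q-1}]}&\frac{p+q}{pq+p+q}&(p-2)(q-2)<4\\
{[2^{p-1},3,2^{s-1},3]}&\frac{p+1+2s}{3p+1+2s(p+1)}&s(p-2)<1\\
{[3,2^{s-1},3,2^{t-1},3]}&\frac{2s+2t+2}{4st+6s+6t+5}&st=0\\
\bottomrule
\end{array}
\]
The second row with $p=1$ contributes $\frac12,\frac12$ to $\mathcal B$, and can be ignored. The other chains are the following.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{llll}
\toprule
\text{type}&\text{chain}&\text{elements of }\mathcal B&(f_2,f_3)\\
\midrule
\sP_q\ (q\ge1)&[3,2^{q-1}]&\frac1{2q+1},\ \frac q{2q+1}&(1,1)\\
\sQ_p\ (p\ge2)&[2^{p-1},4]&\frac2{3p+1},\ 1-\frac{p+1}{3p+1}&(0,1)\\
\sQ'_s\ (s\ge1)&[2,3,2^{s-1},3]&\frac{2s+2}{6s+7},\ 1-\frac{3s+3}{6s+7}&(0,1)\\
\sR_q\ (q\ge2)&[2,3,2^{q-1}]&\frac2{3q+2},\ \frac q{3q+2}&(1,2)\\
\sR'_q\ (q=3,4,5)&[2,2,3,2^{q-1}]&\frac3{4q+3},\ \frac q{4q+3}&(1,2)\\
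\sU_t\ (t\ge0)&[4,2^{t-1},3]&1-\frac{2t+2}{6t+5},\ 1-\frac{3t+2}{6t+5}&(-1,0)\\
\bottomrule
\end{array}
\]
A fork of weight $-e$ with branches $r_i/q_i$ has log discrepancy
\[
\Bigl(\sum\frac1{r_i}-1\Bigr)\Big/\Bigl(e-\sum\frac{q_i}{r_i}\Bigr).
\]
This is the reciprocal of an integer, which is odd unless two of the $r_i$ equal $2$. So a non-cyclic point that is not Du Val is dihedral, and its fork has log discrepancy $\frac12$. It contributes $\frac14,\frac14,\frac12,\frac12$, and we count it as $\sR_2$.

\smallskip
\emph{Step 3. Elimination.}
Since $(f_2,f_3)=(2,3)$, the types that occur are $\sP\sR$, $\sP\sP\sQ$ or $\sP\sP\sP\sU$, possibly with a prime. The conditions $f_4=2$ and $f_6=1$ leave the cases below, in which $q\ge3$.
\[
\begin{array}{lll}
\toprule
\text{singularities}&\text{consequence of }g>1&\text{value contradicting \eqref{eq:f}}\\
\midrule
\sP_q\sR_2\text{ or }\sP_1\sR'_q&\text{impossible}&\\
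\sP_q\sR_3&q\ge6&f_{10}=4\\
\sP_2\sR_q\ (q\ge4)&q\ge7&f_9=7\\
\sP_1\sP_2\sQ_p\ (p\ge4)&p\ge7&f_9=7\\
\sP_1\sP_q\sQ_3&&f_7=6\\
\sP_2\sP_q\sQ_2&q\ge6&f_{10}=4\\
\sP_2\sP_q\sQ'_s&&f_9=7\\
\sP_1\sP_2\sP_q\sU_0&&f_7=6\\
\sP_1\sP_2\sP_q\sU_t\ (t\ge1)&&f_9=7\\
\bottomrule
\end{array}
\]
No case survives.
\end{proof}

\section{A rank-one model}\label{sec:model}

From here to the end of Section \ref{sec:alpha}, $X$ is sparse. For a prime divisor $F$ on or over $X$, let $b_F$ be the supremum of its coefficients for the pairs $(X,B)$ with $0\le B\sim_\bQ-K_X$. By Proposition \ref{prop:third}, $b_F>\frac23$ for some $F$.

\subsection{Construction}

\begin{lemma}\label{lem:construct}
Suppose that $b_F>\frac23$. Then $b_F$ is attained, so $b_F<1$. For every $B$ attaining it there are birational morphisms
\[
X\xleftarrow{\ \psi\ }Z_F\longrightarrow Z'_F\longrightarrow S_F
\]
with the following properties. The morphism $\psi$ extracts exactly $F$, and is the identity if $F\subset X$. The prime divisors of $Z'_F$ are $F$ and the curves of $X$ outside $\Supp B$. Finally, $\rho(S_F)=1$ and $(S_F,b_FF)$ is crepant birational to $(X,B)$.
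\end{lemma}

\begin{proof}
The divisor $F$ has positive coefficient for some klt pair $(X,B)$, so $Z_F$ exists. Replacing a small part of $B$ by a general ample divisor shows that $Z_F$ is of Fano type. So $b_F$ is the largest $t$ for which $-K_{Z_F}-tF$ is pseudo-effective, and it is rational and attained.

Write $K_{Z_F}+b_FF+B'=\psi^*(K_X+B)$. The positive part of $B'$ is semiample. It is not big, by maximality of $b_F$. If it defined a fibration with general fibre $M$, we would have $2=-K_{Z_F}\cdot M=b_F\,F\cdot M$, which is impossible for $\frac23<b_F<1$. So the positive part is zero, and contracting $B'$ gives $Z'_F$.

On $Z'_F$ we have $-K\equiv b_FF$, so a $K$-MMP does not contract $F$. By the same computation it cannot end with a conic bundle. Let $S_F$ be its output.
\end{proof}

By Theorem \ref{thm:acc}, the numbers $b_F$ have a maximum $b$. Put
\[
a:=1-b,\qquad A:=1/a>3 .
\]
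Call $(E,B)$ \emph{extremal} if $E$ has coefficient $b$ for $(X,B)$. The next lemma is a version of \cite[Lemma 8.0.4]{KM} that allows equalities.

\begin{lemma}\label{lem:local}
Let $E$ be an irreducible curve on a surface $T$, and suppose that all log discrepancies of $(T,bE)$ are at least $a$. At each point of $E$ one of the following holds.
\begin{enumerate}
\item $(T,E)$ is plt.
\item $T$ is smooth and $E$ has a node.
\item $T$ is smooth, $E$ has an ordinary cusp, and $A\le5$. Only the divisor of the $(2,3)$-weighted blow-up can have log discrepancy $a$ over this point.
\item $(T,E)$ is lc, and some divisor over the point has log discrepancy $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a reduced curve with coefficient $b$ on a smooth surface. A point of multiplicity at least $3$ yields a coefficient at least $3b-1>b$. A double point that is neither a node nor an ordinary cusp yields the coefficient $4b-2>b$. The three divisors resolving a cusp have log discrepancies $2a$, $3a$ and $6a-1$. This settles the smooth points.

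At a singular point, let $E_i$ be the curves of the minimal resolution and $\gamma_i$ their coefficients for $(T,E)$. We have
\[
a\le\ld(E_i;T,bE)=b(1-\gamma_i)+a\ld(E_i;T,0).
\]
So $\gamma_i\le1$. If $\gamma_i=1$, the point is Du Val and $\ld(E_i;T,bE)=a$. If $E\cdot\sum E_i=1$, we have a log resolution, and (1) or (4) holds.

Otherwise let $\Gamma\le\sum E_i$ be a minimal connected divisor with $E\cdot\Gamma\ge2$. Then $K+E+\Gamma$ is nef over $T$. By the negativity lemma, $\sum\gamma_iE_i-\Gamma$ is zero or has all coefficients positive. It must be zero. Hence the point is Du Val and the crepant boundary is $b(E+\Gamma)$. By the smooth case, $E+\Gamma$ has only nodes along $\Gamma$, and (4) holds.
\end{proof}

\begin{proposition}\label{prop:model}
There is an extremal $(E,B)$ such that every divisor $F\neq E$ centred in the lc locus of $(S_E,E)$ has $\ld(F;S_E,bE)>a$. In particular, case {\rm(4)} of Lemma \ref{lem:local} does not occur on $S_E$.
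\end{proposition}

\begin{proof}
Let $(E,B)$ be extremal, and suppose that $F$ violates the assertion. Then $(F,B)$ is extremal too. Extract $F$ from $Z'_E$ to obtain $Z^+$. By the description of the prime divisors in Lemma \ref{lem:construct}, $Z'_F$ is obtained from $Z^+$ by contracting $E$.

The pair $(Z'_E,E)$ is lc over the lc locus of $(S_E,E)$, so $(K_{Z^+}+E+F)\cdot F\le0$. Since $K_{Z^+}+E+F\equiv a(E+F)$ is big, it has positive degree on $E$. Thus $\ld(E;Z'_F,F)<0$. By Lemma \ref{lem:local}, $F$ has a cusp on $Z'_F$, and $Z^+\to Z'_F$ is its $(2,3)$-weighted blow-up. In particular $E$ is smooth on $Z^+$, so it has no cusp on $Z'_E$.

It therefore suffices to choose $(E,B)$ so that $E$ has a cusp on $Z'_E$ if this is possible, and arbitrarily if it is not.
\end{proof}

\begin{notation}
Fix such a pair $(E,B)$, and write $Z,Z',S$ for its models. Put $G:=K_S+E\equiv aE$ and $\delta:=G\cdot E>0$. Let $t$ be the number of singular points of $S$ on $E$, and let $\pi\colon\tilde S\to S$ be the minimal resolution. Let $N$ be the least positive integer for which $N(K_S+bE)$ is a principal divisor. Then $NB\in|-NK_X|$, so
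\[
N\ge11 .
\]
\end{notation}

\subsection{Lifting complements}

\begin{lemma}\label{lem:lift}
Let $n\ge k\ge1$ be integers with $|kE-nG|\ne\emptyset$. Then $|-nK_X|\neq\emptyset$ in each of the following cases.
\begin{enumerate}
\item $\lambda_C(k/n)<1+\frac1n$ for every curve $C$ contracted by $Z\to S$, where $\lambda_C(s)=\ld(C;S,(1-s)E)$.
\item $n=\fl{kA}$ and $E$ has no cusp.
\item $n=\fl{kA}$, and either $n=kA$, or $A<4$ and $n/k=\fl{2A}/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Gamma\in|kE-nG|$ and put $\Delta=\frac1n((n-k)E+\Gamma)$. Then $n(K_S+\Delta)\sim0$, so the log discrepancies of $(S,\Delta)$ lie in $\frac1n\bZ$. In case (1) they are at most $1$ along the curves $C$. The crepant boundary on $Z$ is then effective, and we push it forward to $X$.

We reduce the other cases to (1). The function $\lambda_C$ is affine, and $\lambda_C(a)\le1$. Unless $C$ lies over a cusp, $\lambda_C(0)\ge0$, and so $\lambda_C(k/n)\le kA/n<1+\frac1n$.

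Over a cusp, $C$ is toric with respect to the log resolution. Hence $\lambda_C(s)=is-j$ for integers $i\ge6j\ge0$, and $i/(j+1)\le A$. If $A<4$, this forces $j\le1$, so $i/(j+1)\le\fl{2A}/2$. In case (3) we thus have $i/(j+1)\le n/k$, that is, $\lambda_C(k/n)\le1$.
\end{proof}

\section{Classification of the rank-one models}\label{sec:class}

\subsection{Positive arithmetic genus}

Suppose that $p_a:=p_a(E)\ge1$. The curve $E$ is isomorphic to its transform on $\tilde S$. By adjunction this transform has positive square, and $h^0(K_{\tilde S}+E)=p_a$. Successively contracting $(-1)$-curves disjoint from $E$, we obtain $\varphi\colon\tilde S\to Y$ with $L:=K_Y+E$ nef. Write the image on $Y$ of the crepant boundary as $bE+a\Theta$, where $\Theta=\sum\theta_hh$. Then
\[
E\equiv AL+\Theta,\qquad \theta_h\le A-1,
\]
and the components of $\Theta$ are $\pi$-exceptional. We claim that
\begin{equation}\label{eq:big}
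\theta_h>1\quad\text{if $h\subset Y$ is $\pi$-exceptional and $E\cdot h>0$ or $L\cdot h>0$.}
\end{equation}
Indeed, on $\tilde S$ such a curve is a near curve or has square at most $-3$. Its coefficient is accordingly at least $\frac b2$ or at least $\frac13$.

A \emph{cut} is a curve of $\tilde S$ contracted by $\varphi$ but not by $\pi$. Let $\mu_C$ be the discrepancy of a cut $C$ over $Y$. Cuts have coefficient zero, so
\begin{equation}\label{eq:cut}
\ord_C\Theta=A\mu_C,\qquad G\sim\pi_*\varphi^*L+\sum\mu_CC .
\end{equation}
If $\varphi$ is not an isomorphism over a point, then there is a cut over that point, and $\Theta$ has multiplicity at least $A$ there.

\begin{lemma}\label{lem:genus2}
We have $p_a\le1$.
\end{lemma}

\begin{proof}
Suppose that $p_a\ge2$. If $L^2>0$, the inequality $\chi(K_Y+L)\ge0$ reads $(A-2)L^2+\Theta\cdot L\le2$. By \eqref{eq:big}, $L^2=1$ and $\Theta\cdot L=0$, so $A=L\cdot E=4$. Since $\Theta^2=\Theta\cdot E\ge0$, the Hodge index theorem gives $\Theta=0$. Then $E\sim4G$ and $N=4$, a contradiction.

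So $L^2=0$, and $L\sim(p_a-1)M$ for the fibre $M$ of a $\bP^1$-fibration with $E\cdot M=\Theta\cdot M=2$. By \eqref{eq:big} there is exactly one horizontal $\pi$-exceptional curve $h$. It is a section, and $\theta_h=2$. As $\rho(S)=1$, every fibre of $\tilde S$ has exactly one component that is not $\pi$-exceptional.

For a fibre $F$ of $Y$, let $c=c(F)$ be the coefficient in $\Theta$ of the component meeting $h$. Adjunction on $h$ gives
\begin{equation}\label{eq:sumc}
\sum_Fc(F)=(\Theta-2h)\cdot h=4-E\cdot h-(A-2)(p_a-1)<3 .
\end{equation}
In particular $A\le6$. An irreducible fibre meets $E$ twice, so it is not $\pi$-exceptional. It has $c=0$, and no cut lies over it.

A component $C$ of a reducible fibre satisfies $\Theta\cdot C=E\cdot C=-K_Y\cdot C$, so it is a $(-1)$-curve or a $(-2)$-curve. There are two kinds of such fibres, and these equations determine $\Theta$ on them.
\begin{itemize}
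\item $F$ is a reduced chain with $(-1)$-curves at both ends. Starting from the component meeting $h$, the coefficients are $c,c-1,\dots$ in each direction.
\item $F$ has two reduced components, with coefficients $c$ and $c-1$. They meet the first curve of a chain of double components. This chain has coefficients $2c-2,2c-3,\dots$ and ends with the only $(-1)$-curve.
\end{itemize}
In both cases $c\ge1$. If $c<\frac32$, some $(-1)$-curve in $F$ has coefficient less than $1$. By \eqref{eq:big} it is not $\pi$-exceptional and has coefficient $0$. Then $c=1$, and no cut lies over $F$.

By \eqref{eq:sumc}, there is therefore a fibre $F_1$ such that all other fibres have integral $c$ and no cuts. Let $C_1\subset S$ be the irreducible image of $F_1$. The divisor $\Theta-c(F_1)F_1$ is integral, and differs from $E$ by an integral multiple of $M$ up to linear equivalence. Together with \eqref{eq:cut}, this shows that $E$ and $G$ are linearly equivalent on $S$ to integral multiples of $C_1$. Hence $|kE-nG|\ne\emptyset$ whenever $n\le kA$.

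If $E$ has no cusp, Lemma \ref{lem:lift} with $k=1$ contradicts sparseness. If $E$ has a cusp, then $A\le5$, and the same lemma with $k=2$ does so when $A<4$ or $2A\in\bZ$. Finally let $A>4$. Then \eqref{eq:sumc} gives $p_a=2$ and $c(F)<2$. So all coefficients of $\Theta$ are at most $2$, and $\varphi$ is an isomorphism. Every reducible fibre then has a $(-1)$-curve of coefficient $0$. Thus $2c(F)\in\bZ$, and $2A\in\bZ$ by \eqref{eq:sumc}.
\end{proof}

\begin{lemma}\label{lem:genus1}
If $p_a=1$, then $E$ has no cusp and $N=11$.
\end{lemma}

\begin{proof}
\emph{Step 1. The tree $\Theta$.}
We have $L\cdot E=0$, so $L\sim0$ and $\Theta\equiv E\sim-K_Y$ is nef and big. By \eqref{eq:cut},
\begin{equation}\label{eq:multiple}
kE-nG\sim(kA-n)\sum\mu_CC\qquad\text{whenever $k\Theta$ is integral.}
\end{equation}
There is at least one cut, as $G\not\equiv0$. Call the $t$ near curves \emph{lines}. By \eqref{eq:big}, the degree $d=K_Y^2$ satisfies
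\[
d=\sum_{\text{lines }v}\theta_v>t\ge1 .
\]
So the lines are $(-1)$-curves on $Y$, and the other components of $\Theta$ are $(-2)$-curves. If $\Gamma=\Supp\Theta$, then $(K_Y+\Gamma)\cdot E=t-d<0$, so $|K_Y+\Gamma|=\emptyset$. Hence the connected curve $\Gamma$ is a tree with simple normal crossings.

The equations $\Theta\cdot h=E\cdot h$ say that
\begin{equation}\label{eq:harm}
\sum_{h'\text{ adjacent to }h}\theta_{h'}=
\begin{cases}\theta_h+1&\text{if $h$ is a line,}\\2\theta_h&\text{otherwise.}\end{cases}
\end{equation}
In particular, once the coefficients along a path have decreased to a value at most $1$, they keep decreasing, and no line follows. A cut is a weighted blow-up of a node of $\Gamma$. If it has weights $(p,q)$ and the two branches have coefficients $\theta,\theta'$, then $\mu_C=p+q-1$ and
\begin{equation}\label{eq:pq}
p(A-\theta)+q(A-\theta')=A .
\end{equation}
Distinct lines lie over distinct points of $S$, so every path joining two lines contains a node with a cut over it.

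\smallskip
\emph{Step 2. The case where all lines have integral coefficients.}
For each line $v$, blow up $\theta_v$ times along $E$, starting at $v\cap E$. The transform of $E$ is now anticanonical of square zero. It is disjoint from, and numerically equivalent to, an effective $\bQ$-divisor that is supported on a tree and pushes forward to $\Theta$.

We obtain a relatively minimal elliptic fibration with a fibre $kE$. The tree supports a fibre of type $\mathrm I_n^*$, $\mathrm{IV}^*$, $\mathrm{III}^*$ or $\mathrm{II}^*$. Additive fibres are not multiple. So $k\Theta$ is integral with multiplicity at most $11$ everywhere, and $k=1$ if $E$ has a cusp. As there is a cut, $kA\le11$.

If $E$ has no cusp, \eqref{eq:multiple} and Lemma \ref{lem:lift} force $kA=11$, and then $N=11$. If $E$ has a cusp, then $A\le5$, and we claim that $2A\in\bZ$. We may assume that $A\notin\bZ$. All coefficients of $\Theta$ are then at most $3$. So \eqref{eq:pq} gives $(p+q)\max\{1,A-3\}\le A$, whence $p+q\le3$. It also gives $(p+q-1)A\in\bZ$, which proves the claim. Now \eqref{eq:multiple} gives $N\le10$, a contradiction.

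\smallskip
From now on, suppose that some $\theta_v\notin\bZ$. Then $t\ge2$, and we seek a contradiction. Consider paths joining two lines $v_1,v_2$ and containing no other line. By \eqref{eq:harm}, the coefficients along such a path form a concave sequence, so all exceed $1$. Call the components adjacent to the path its \emph{sections}. By \eqref{eq:harm}, their coefficients add up to $2$. Starting from either end, the coefficients on the path increase by $1$ at each step until a section is met.

\smallskip
\emph{Step 3. Every such path has one section.}
Then the coefficients on the subtree spanned by the lines are congruent modulo $\bZ$, and are not integers. A section has coefficient $2$, so it does not lie on this subtree. Hence $t=2$.

Let $c$ be the largest coefficient on the path. It occurs where the section is attached. From $d\in\bZ$ we get $c\in\frac12+\bZ$, and the cut on the path gives $2c-1\ge A>3$. The other neighbours of the section have coefficients at least $1$, with sum $4-c$. So $c=\frac52$, and the tree continues beyond the section with coefficients $\frac32,1,\frac12$. Equation \eqref{eq:pq} with $(\theta,\theta')=(\frac52,\frac32)$ and $A\ge c+1$ gives $A=4$. By \eqref{eq:multiple}, $N\le8$, a contradiction.

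\smallskip
\emph{Step 4. Some path has several sections.}
The first or the last section along the path has coefficient at most $1$. Say it is the first, $h$. The component it meets has coefficient at most $2\theta_h\le2$, so that component is $v_1$.

Let $v'$ follow $v_1$ on the path. Every section meeting $v_1$ has coefficient at least $\theta_{v_1}/2$, and $\theta_{v'}>1$. By \eqref{eq:harm}, $h$ is the only such section, and $\theta_{v'}\le2$. There is no cut over $v_1\cap h$ or beyond $h$, because the multiplicities there are at most $3$.

On $\tilde S$ the curve $v_1$ is an end of a $\pi$-exceptional chain. So it meets a cut over $v_1\cap v'$, of weights $(p,1)$. By \eqref{eq:pq}, $\theta_{v'}=p(A-\theta_{v_1})>p$, so $p=1$. The chain therefore consists of $r-1\ge2$ curves of square $-2$, and $\theta_h=(A-1)\frac{r-2}r\le1$. It follows that $r=3$, and
\[
A=4-3\tau,\qquad\theta_h=1-\tau,\qquad\theta_{v_1}=2-2\tau,\qquad 0\le\tau<\tfrac13 .
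\]

All sections have coefficient greater than $\frac12$. If there were three, all would have coefficient less than $1$, and the same argument would apply at $v_2$. By concavity each section would then have coefficient at least $1-\tau>\frac23$, which is impossible. So there is one other section $h'$, with coefficient $1+\tau$. It is attached at some distance $i\ge1$ from $v_1$. The coefficients on the path are
\[
2-2\tau,\ 2-\tau,\ \dots,\ 2+(i-2)\tau,
\]
after which they drop by $1$ at each step.

Put $i_0=3$ if $h'$ is a line, and $i_0=4$ otherwise. The coefficients of the remaining neighbours of $h'$ add up to $(i_0-i)\tau\in[0,1)$, so no line lies beyond $h'$. Since some $\theta_v\notin\bZ$, we have $\tau>0$. Summing over the lines gives $d\equiv(i-i_0)\tau\pmod\bZ$. Hence $i=i_0$, and $h'$ is an end of the tree.

Thus $\Theta=\Theta_0+\tau\Theta_1$, where $\Theta_0,\Theta_1$ are integral and the coefficients of $\Theta_1$ are at most $i-2$. The equations \eqref{eq:harm} hold identically in $\tau$, so $\Theta_1^2=\Theta_1\cdot\Theta=0$. By the Hodge index theorem, $\Theta_1\sim0$ and $\Theta_0\sim E$. The inequality $2+(i-2)\tau\le A-1$ gives $(i+1)\tau\le1$. For every cut $C$ we obtain
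\[
\ord_C\Theta_0\ge(4-3\tau)\mu_C-(i-2)\tau(\mu_C+1)>3\mu_C-1 .
\]
Hence $|E-3G|\ne\emptyset$. By Lemma \ref{lem:lift}, $E$ has a cusp and $A\ge\frac72$.

If $i=4$, restricting $\Theta_1\sim0$ to $E$ gives $2(v_1\cap E)\sim2(v_2\cap E)$. This is impossible, since $\operatorname{Pic}^0(E)=\bC$ has no torsion. If $i=3$, the path from $h'$ to $v_2$ carries a cut. So $3+2\tau\ge4-3\tau$, and $A\le\frac{17}5$, a contradiction.
\end{proof}

\subsection{Smooth rational curves}

For the rest of this section, $E\simeq\bP^1$. Let $r_1,\dots,r_t$ be the orders of the singular points on $E$, so that $\delta=t-2-\sum1/r_j$.

\begin{lemma}\label{lem:three}
We have $t=3$, and $S\setminus E$ has only Du Val singularities.
\end{lemma}

\begin{proof}
Since $\delta>0$, Theorem \ref{thm:bel} gives $t\in\{3,4\}$. Suppose that $t=4$. Then $S\setminus E$ is smooth, and it is $\bQ$-acyclic because $\rho(S)=1$. Let $e$ be the square of $E$ on $\tilde S$. By adjunction the coefficients of the near curves add up to $2+ae$. So
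\[
2+ae\ge b(2+\delta),
\]
and in particular $e\ge-1$.

We use Pinkham's construction \cite{Pin}. The section defining $E$ is a homogeneous function on $\Spec\bigoplus_{n\ge0}H^0(S,nE)$, with general fibre $S\setminus E$. By \eqref{eq:restrict} and vanishing, its special fibre is $\Spec\bigoplus_nH^0(E,\fl{nE|_E})$. The resolution graph of this singularity is a star with central weight $-(e+4)$ and arms of determinants $r_j$. Theorem \ref{thm:BS} gives $e=-1$ and $\delta\ge\frac12$. Then $1+b\ge\frac52b$, contradicting $b>\frac23$. Hence $t=3$.

Put $K=K_{\tilde S}$, and let $R$ be the sum of $E$ and all $\pi$-exceptional curves. It consists of $10-K^2$ smooth rational curves $E_i$, so
\[
\chi(T_{\tilde S}(-\log R))=2K^2-10-\sum(E_i^2+1)=K\cdot(K+R).
\]
Here $h^0=0$ because $K+R$ is big. Also $h^2=h^0(\Omega^1(\log R)\otimes K)=0$ by Bogomolov--Sommese vanishing, because $-K$ is big. Thus $K\cdot(K+R)\le0$.

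Let $R_0\le R$ be the support of the crepant boundary, and let $o$ be the number of points of $S\setminus E$ that are not Du Val. The class $K+R_0$ is a combination of all components of $R_0$ with coefficients in $(0,1)$, and $R_0$ supports $\pi^*E$. By vanishing,
\[
0\le\chi(2K+R_0)=K\cdot(K+R)-o .
\]
So $o=0$.
\end{proof}

Let $x_1\ge x_2\ge x_3$ be the coefficients of the three far curves. By \eqref{eq:far}, $N$ is the common denominator of $a,x_1,x_2,x_3$.

\begin{lemma}\label{lem:twig}
The order $r_j$ is the least positive integer $r$ with $rx_j+a\in\bZ$. Moreover, there is an integer $q\ge1$ such that $x_j=\frac bq$ or $\frac1{q+1}<x_j<\frac bq$.
\end{lemma}

\begin{proof}
Drop the index $j$. A smaller solution $r'x+a=\ell'$ would give a vector $(\ell',r')$ in the interior of the cone at which the log discrepancy function is $a$. This contradicts Proposition \ref{prop:model}.

Let $q=\fl{r/\ell}$. The vector $(1,q)$ lies in the cone, so $qx\le b$. If $x>a$, then $(q+1)x\ge(r+1)x/\ell>1$. If $x\le a$, then $qx\ge(r-\ell+1)x/\ell\ge b$.
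\end{proof}

Call an integer $m$ \emph{good} if $ma\notin\bZ$. For good $m$, no $mx_j$ is an integer, by \eqref{eq:far}. Put
\[
H_m:=h^0\bigl(S,-(m-1)K_S-\fl{mb}E\bigr),\qquad c(m):=\sum_j\fl{mx_j}.
\]
The divisor defining $H_m$ is numerically $(a-\{ma\})E$. Its degree on $E$ is less than $\delta<1$, so $H_m\le1$ by \eqref{eq:restrict}. By duality and vanishing, $H_m=\chi(\fl{m(K_S+bE)})$. Lemma \ref{lem:RR} now gives
\[
H_{-m}-H_m=\saw{ma}+\sum_j\saw{mx_j}.
\]
Since $H_1=1$ and $H_{-1}=0$, we obtain
\begin{equation}\label{eq:count}
x_1+x_2+x_3=b,\qquad c(m)=m-2-\fl{ma}+H_m-H_{-m}.
\end{equation}

The last step of the next proof is a rational version of the Skolem--Bang criterion for disjoint Beatty sequences \cite{Ban,Sko}.

\begin{lemma}\label{lem:beatty}
For $i\ne j$ there are positive integers $p,q$ with $px_i+qx_j=1$.
\end{lemma}

\begin{proof}
Call the numbers $k/x_j$, $k\in\bZ$, the \emph{events} of $x_j$. Let $m<m'$ be consecutive good integers. The interval $[m,m']$ contains $c(m')-c(m)$ events in total, and
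\[
c(m')-c(m)\le(m'-m)-(\fl{m'a}-\fl{ma})+H_{m'}+H_{-m}.
\]
There are three cases.
\begin{itemize}
\item $m'=m+1$ and $\fl{m'a}=\fl{ma}$. Then $H_{m'}=H_{-m}=0$ for degree reasons.
\item $m'=m+1$ and $\fl{m'a}=\fl{ma}+1$. The divisors defining $H_{m'}$ and $H_{-m}$ add up to $G$, and $h^0(G)=0$ by \eqref{eq:restrict}. So $H_{m'}+H_{-m}\le1$.
\item $m'=m+2$ and $(m+1)a\in\bZ$. The two divisors are $\mp(m+1)(K_S+bE)$. So $H_{m'}=H_{-m}=0$ unless $N\mid m+1$.
\end{itemize}
Thus $[m,m']$ contains at most one event, unless $N\mid m+1$. In that case all its events equal $m+1$. Consequently, if $x_i$ and $x_j$ both have an event in an interval $[n-1,n]$ with $n\in\bZ$, then these events are the same multiple of $N$.

So the lattice $\Lambda=\bZ^2+\bZ(x_i,x_j)$ meets the box $[0,x_i]\times[0,x_j]$ only in $0$ and $(x_i,x_j)$. The point $(x_i,x_j)$ is thus an irreducible element of the semigroup $\Lambda\cap\bR_{\ge0}^2$, and lies on a compact edge of the convex hull of its nonzero elements. Adjacent lattice points on this edge form a basis of $\Lambda$. Hence the linear form equal to $1$ on the edge has positive integral coefficients.
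\end{proof}

\begin{proposition}\label{prop:list}
The only possibilities are the following.
\[
\begin{array}{cccc}
\toprule
N&Na&(Nx_1,Nx_2,Nx_3)&(r_1,r_2,r_3)\\
\midrule
11&1&(5,3,2)&(2,7,5)\\
13&1&(5,4,3)&(5,3,4)\\
14&2&(5,4,3)&(8,3,4)\\
17&2&(7,5,3)&(7,3,5)\\
19&3&(7,5,4)&(5,7,4)\\
\bottomrule
\end{array}
\]
\end{proposition}

\begin{proof}
Let $m$ be good with $2\le m\le7$. By Lemma \ref{lem:lift}(2) with $n=m-1$ and $k=\fl{ma}$, we have $H_m=0$. If $\{ma\}<b$, then $H_{-m}=0$ for degree reasons. If $\{ma\}=b$, then $H_{-m}=0$ because $N\nmid m+1$. Hence
\[
c(m)=m-2-\fl{ma}\qquad\text{if }2\le m\le7\text{ and }0<\{ma\}\le b .
\]
In particular $c(2)=0$, so $x_1<\frac12$. We refer to the equation of Lemma \ref{lem:beatty} as the \emph{relation} between $x_i$ and $x_j$.

\smallskip
\emph{Case 1: $3<A<4$.}
Here $c(4)=1$ and $c(5)=2$. By Lemma \ref{lem:twig}, $\frac13<x_1\le\frac b2$ and $x_2=\frac b3$. Then $x_1+2x_2$ and $2x_1+x_2$ are less than $1$, whereas $x_1+3x_2$ and $2x_1+2x_2$ exceed $1$. So $x_1$ and $x_2$ have no relation, a contradiction.

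\smallskip
\emph{Case 2: $4\le A<6$.}
From $c(3)=1$ and Lemma \ref{lem:twig} we get $\frac13<x_1\le\frac b2$ and $x_2\le\frac b3$. If $x_2<\frac14$, then $x_2\le\frac b4$, and \eqref{eq:count} forces $x_2=x_3=\frac b4$. These have the common event $4/b<N$, which is impossible. So $x_2\ge\frac14$, and the relation between $x_1$ and $x_2$ must be $2x_1+x_2=1$. For $A=4$ this gives $N=8$, so $A>4$.

Now $x_3=b-\frac12(1+x_2)>\frac b6$, and $c(6)=3$ gives $x_3<\frac16$. By Lemma \ref{lem:twig}, $x_3=\frac b5$, and so $x_2=\frac{8b}5-1$. The bounds on $x_2$ become $\frac{25}{32}\le b\le\frac{15}{19}$. Evaluating at the two endpoints, the relation $px_2+qx_3=1$ gives
\[
8p+5q\le32,\qquad5p+3q\ge19 .
\]
The only solution is $(p,q)=(2,3)$, so $b=\frac{15}{19}$ and $x_1=\frac7{19}$. The cone of the first point has $(\ell,r)=(5,13)$. It contains $(2,5)$, which has log discrepancy $\frac3{19}<a$, a contradiction.

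\smallskip
\emph{Case 3: $A\ge6$.}
From $c(3)=1$ and $c(4)=2$ we get $x_3<\frac14<x_2<\frac13<x_1$. From $c(5)=3$, exactly one of $x_1>\frac25$ and $x_3>\frac15$ holds. Moreover $x_3>\frac17$. For $A\ge7$ this follows from $c(6)=4$. For $A<7$ it follows from $c(7)=4$, since $x_1\le\frac b2<\frac37$ and $x_2\le\frac b3<\frac27$.

The relation between $x_1$ and $x_2$ is $2x_1+x_2=1$ or $x_1+2x_2=1$. Write $px_2+qx_3=1$ for the relation between $x_2$ and $x_3$.

Suppose that $2x_1+x_2=1$. Then $x_1<\frac38$, so $x_3>\frac15$. The other relations must satisfy $x_1+3x_3=1$ and $p+q=4$. Hence $x_3\in\{\frac4{19},\frac3{14},\frac29\}$. The first two values are the rows $N=19$ and $N=14$, and the last gives $N=9$.

Suppose that $x_1+2x_2=1$. Since $x_1>\frac25$ or $x_3>\frac15$, we have $2x_1+2x_3>1$. This leaves three possible relations between $x_1$ and $x_3$.
\begin{itemize}
\item $x_1+4x_3=1$. Then $1/x_3=2p+q$ lies strictly between $6$ and $7$, which is absurd.
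\item $x_1+3x_3=1$. Then $3/x_2=3p+2q\in\{10,11\}$. This gives $N=10$ or the row $N=11$.
\item $2x_1+x_3=1$. Then $x_3=4x_2-1$, so $\frac{4-p}{q+1}=4-\frac1{x_2}\in(\frac12,\frac45)$. Thus $(p,q)=(1,3)$, $(1,4)$ or $(2,2)$. This gives the rows $N=13$ and $N=17$, or $N=10$.
\end{itemize}
Since $N\ge11$, only the five rows remain. Lemma \ref{lem:twig} gives the orders.
\end{proof}

\subsection{The indices 17 and 19 do not occur}

\begin{lemma}\label{lem:orders}
On $Z'$, the curve $E$ passes through exactly three singular points, of orders $j_k\le r_k$ with $\sum1/j_k<1$. Every curve contracted by $Z'\to S$ to a point of $E$ has $j\ge2$, in the notation of \eqref{eq:toric}. If $N\in\{13,14\}$, then $(K_{Z'}+E)\cdot E\ge\frac1{20}$, and the $j_k$ do not include both $2$ and $3$.
\end{lemma}

\begin{proof}
The curves in question have coefficient zero, so they satisfy $j+qa=r$. Among those over the $k$-th point, the one adjacent to $E$ has the smallest $j$. Call this value $j_k$, and put $j_k=r_k$ if there is no such curve. As $E$ is big on $Z'$,
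\[
1-\sum1/j_k=(K_{Z'}+E)\cdot E=aE^2>0 .
\]
This proves the first two assertions.

For $N=13$, all $j_k\le5$. For $N=14$, a curve over the third point would satisfy $p-\frac3{14}q=1$ and $0<q<28$. The only solution $(4,14)$ is not primitive, so $j_3=4$. The last assertion follows in both cases.
\end{proof}

\begin{lemma}\label{lem:1719}
We have $N\notin\{17,19\}$.
\end{lemma}

\begin{proof}
Put $n=7$ if $N=17$, and $n=5$ if $N=19$. Then $(E-nG)\cdot E=(A-n)\delta$ equals $\frac15+\frac27$ or $\frac25+\frac17$, respectively. The $r_j$ are pairwise coprime, so $\fl{(E-nG)|_E}$ has degree $0$. By \eqref{eq:restrict} and vanishing, $|E-nG|\ne\emptyset$.

We check Lemma \ref{lem:lift}(1). Only curves $C$ over points of $E$ matter. The ratio $A/n$ is $\frac{17}{14}$ or $\frac{19}{15}$. If $C$ has positive coefficient, then \eqref{eq:toric} gives
\[
\lambda_C(\tfrac1n)<\tfrac An\bigl(1-\tfrac1N\bigr)=1+\tfrac1n .
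\]
If $C$ has coefficient zero, then $N\mid q$ by \eqref{eq:far}, so $j\equiv r\pmod{Na}$. Together with $j\ge2$, this gives $j/r\ge\frac25$. Hence
\[
\lambda_C(\tfrac1n)\le1+\tfrac35\bigl(\tfrac An-1\bigr)<1+\tfrac1n .
\]
So $|-nK_X|\neq\emptyset$, a contradiction.
\end{proof}

We summarize the results of this section.

\begin{theorem}\label{thm:class}
If $X$ is sparse, then $(S,E)$ is lc and $N\in\{11,13,14\}$. If $N\ne11$, then $E\simeq\bP^1$, and Proposition \ref{prop:list} and Lemma \ref{lem:orders} apply.
\end{theorem}

\section{The minimal volume and uniqueness}\label{sec:volume}

In this section $\lambda_C(s)$ is computed on $Z'$, and $\delta':=(K_{Z'}+E)\cdot E=aE^2>0$. The pair $(Z',E)$ is lc. The curves $C$ contracted by $Z\to Z'$ are components of $B$, so $\lambda_C(a)\le1-\frac1N$.

\begin{proposition}\label{prop:volume}
Suppose that $K_X^2<\frac1{26400}$. Then $N=A=11$, and $E\subset Z'$ is a smooth rational curve through three singular points, of orders $2,3,7$. Moreover, $Z$ contains the divisor $C_0$ with $(j,q)=(1,59)$ over the point of order $7$.
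\end{proposition}

\begin{proof}
Suppose that $s>a$ and $\lambda_C(s)\le1$ for all these curves $C$. Then $-K_Z$ is the sum of the pullback of $(s-a)E$ and an effective divisor. Hence
\begin{equation}\label{eq:vol}
K_X^2\ge\vol(-K_Z)\ge a\delta'\Bigl(\frac sa-1\Bigr)^2 .
\end{equation}
The value $s/a=N/(N-1)$ is always allowed, since $\lambda_C(0)\ge0$. Over a plt point we may instead use \eqref{eq:toric} in the form
\begin{equation}\label{eq:refine}
\lambda_C(s)=\frac jr+\frac sa\Bigl(\lambda_C(a)-\frac jr\Bigr).
\end{equation}

If $N=14$, then $a=\frac17$ and $\delta'\ge\frac1{20}$, so $K_X^2\ge\frac1{23660}$.

If $N=13$, then $a=\frac1{13}$, $\delta'\ge\frac1{20}$ and $j/r\ge\frac15$. By \eqref{eq:refine} we may take $s/a=\frac{52}{47}$. So $K_X^2\ge\frac1{260}(\frac5{47})^2>\frac1{23000}$.

Thus $N=11$, and $K_X^2\ge a\delta'/100$. By Lemma \ref{lem:adj}, $a\delta'\ge\frac1{264}$ unless $a=\frac1{11}$ and $\delta'=\frac1{42}$. So these equalities hold.

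Finally take $s/a=\frac{55}{48}$. By \eqref{eq:refine}, $\lambda_C(s)\le1$ if $j/r\ge\frac27$ or $\lambda_C(a)\le\frac9{11}$. The only other possibility is $j=1$, $r=7$ and $\lambda_C(a)=\frac{10}{11}$, which is $C_0$. If $C_0$ is not on $Z$, then \eqref{eq:vol} gives $K_X^2\ge\frac1{462}(\frac7{48})^2>\frac1{22000}$.
\end{proof}

\begin{theorem}\label{thm:unique}
If $X$ is sparse and $K_X^2<\frac1{26400}$, then $X\simeq X_{354}$.
\end{theorem}

\begin{proof}
\emph{Step 1. The anticanonical class.}
Let $Z_0\to Z'$ extract only $C_0$. On $Z_0$ we have
\[
E^2=\frac{11}{42}-\frac{59}7=-\frac{49}6,\qquad E\cdot C_0=1,\qquad C_0^2=-\frac7{59}.
\]
Put $P:=-(K_{Z_0}+\frac{44}{49}E)\equiv\frac6{539}E+\frac1{11}C_0$. Then
\[
P\cdot E=0,\qquad P\cdot C_0=\frac1{49\cdot59},\qquad P^2=\frac1{31801},
\]
so $P$ is nef and big.

We claim that the crepant boundary $\Xi$ of $(Z_0,\frac{44}{49}E)$ on $Z$ is effective. Over the points of orders $2$ and $3$, this follows from \eqref{eq:refine} with $s/a=\frac{55}{49}$. No curve of $Z$ lies between $E$ and $C_0$, since it would have $\lambda_C(a)\ge1$. On the cone spanned by $C_0$ and $(1,0)$, the log discrepancy of the new pair is $\lambda_C(\frac6{59})$. By \eqref{eq:refine}, this is at most
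\[
\frac17+\frac{66}{59}\Bigl(\frac{10}{11}-\frac17\Bigr)=1 .
\]
Away from $E$ nothing changes, so the claim holds.

Thus $-K_Z\equiv P+\Xi$, and $P$ is orthogonal to all components of $\Xi$, including $E$. In particular $P$ descends to $X$. If $\psi_*\Xi\neq0$, then $-K_X\cdot\psi_*\Xi=(\psi_*\Xi)^2<0$, which is absurd. So $P\equiv-\psi^*K_X$. Since $-K_X$ is ample, $Z=Z_0$ and $\psi$ contracts $E$. Therefore $B=\frac1{11}C_0$ and $C_0\in|-11K_X|$.

\smallskip
\emph{Step 2. The anticanonical ring.}
Let $\mathcal R=\bigoplus_nH^0(X,-nK_X)$, and let $w\in\mathcal R_{11}$ define $C_0$. Let $\mathcal C$ be the preimage of $C_0$ in the smooth orbifold associated with $X$. By vanishing,
\[
\mathcal R/(w)=\bigoplus_nH^0(\mathcal C,-nK_X).
\]
The curve $C_0$ passes through two singular points of $X$. One has order $59$, and $\mathcal C$ is smooth there. The other is $\psi(E)$, a cyclic quotient point of order $2\cdot3\cdot\frac{49}6=49$. On its smooth cover, $\psi$ becomes the $(2,3)$-weighted blow-up, and the cover is totally ramified along $E$. As $C_0$ meets $E$ transversally at a smooth point of $Z$, the curve $\mathcal C$ has an ordinary cusp there.

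The normalization of $\mathcal C$ is therefore the weighted projective line with coordinates $z,\xi$ of degrees $49,59$, and the cusp lies under $\xi=0$. By its degree, $-K_X$ pulls back to $\cO(1)$. A section descends to $\mathcal C$ exactly when it has no term linear in $\xi$. So $\mathcal R/(w)=\bC[\xi^3,\xi^2,z]$. Hence
\[
\mathcal R=\bC[x,y,z,w]/(f),\qquad\deg(x,y,z,w)=(177,118,49,11),\qquad\deg f=354 .
\]
There are four monomials of degree $354$, so after scaling
\[
f=x^2+y^3+c_1z^7w+c_2yzw^{17}.
\]
If $c_1=0$, the slice $z=1$ is not klt. If $c_2=0$, the slice $w=1$ is not klt. Both are impossible, since $\Spec\mathcal R$ is klt away from its vertex. Scaling again gives $c_1=c_2=1$.
\end{proof}

\section{The \texorpdfstring{$\alpha$}{alpha}-invariant}\label{sec:alpha}

\begin{theorem}\label{thm:alpha}
If $X$ is sparse, then $\lct(X,B)\le\frac{21}2$.
\end{theorem}

\begin{proof}
If $E$ is a curve on $X$, then $\lct(X,B)\le1/b$. So assume that $\psi$ contracts $E$. Then $E$ is a smooth rational curve on $Z$.

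By Theorem \ref{thm:class}, the morphism $Z\to S$ is toric over each singular point of $S$ on $E$ and over each node of $E$. It is an isomorphism over the other points of $E$. For each branch of $E$ at one of these points, consider the adjacent ray in the fan of $Z$. Let $\beta$ be its coefficient, and let $j$ be the order of the corresponding point of $E\subset Z$. If nothing is extracted, then $\beta=0$. Every nonzero $\beta$ is at least $\frac1N$.

Put $a_X=\ld(E;X,0)$. On $Z$ we have
\[
a_XE^2=(K_Z+E)\cdot E=-2+\sum\Bigl(1-\frac1j\Bigr),\qquad(a-a_X)E^2=\sum\frac\beta j .
\]
Let $u$ be the number of branches with $\beta>0$. We have $u\ge1$, because $\ord_EB=a_X-a$ is maximal and hence positive. Put
\[
\eta:=u-2+\sum_{\beta=0}\Bigl(1-\frac1j\Bigr).
\]
Then
\[
\lct(X,B)\le\frac{a_X}{a_X-a}=\frac{\sum_{\beta>0}1/j-\eta}{\sum\beta/j},
\]
so it suffices to prove that
\begin{equation}\label{eq:eta}
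\sum_{\beta>0}\frac1j\Bigl(1-\frac{21}2\beta\Bigr)\le\eta .
\end{equation}
Each term on the left is at most $\frac14$, and at most $\frac1{22}$ if $N=11$.

The morphism $Z\to Z'$ is an isomorphism at the points with $\beta=0$, and the different of $(Z',E)$ has coefficients at most $1$. Hence $\eta\ge\delta'>0$. If $u\ge3$, then $\eta\ge u-2\ge\frac u4$. If $u=2$, then $\eta\ge\frac12$. If $u=1$, then $\eta\ge\frac14$, unless the orders $j>1$ with $\beta=0$ are exactly $2$ and $3$. In that case $\eta=\frac16$, and $N=11$ by Lemma \ref{lem:orders}. So \eqref{eq:eta} holds in every case.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ is not exceptional, then $\alpha(X)\le1$, and $X$ has an $n$-complement with $n\le6$ by \cite[Inductive Theorem 2.3]{Sho}.

Let $X$ be exceptional. Then every member of $|-nK_X|$ gives an $n$-complement. If $X$ is not sparse, all three assertions follow from Proposition \ref{prop:small}. If $X$ is sparse, then (1) follows from Theorem \ref{thm:unique}, and (2) from Theorem \ref{thm:alpha}. Finally $B$ is an $N$-complement, and $N\in\{11,13,14\}$ by Theorem \ref{thm:class}. This proves (3).
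\end{proof}

\end{document}
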